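\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\dt{\delta}
\def\om{\omega}
\def\pt{\partial}
\def\be{\mathbf e}
\def\bi{\mathbf i}
\def\one{\mathbf 1}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\DeclareMathOperator{\re}{Re}

\title[Arnold diffusion in the planetary problem]{Arnold diffusion in the planetary problem near circular coplanar motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Arnold diffusion in the spatial planetary problem, arbitrarily close to circular coplanar motions, for any number $n\geq2$ of planets, almost all mass ratios and near any semi-major axes. The Laplace--Lagrange amplitudes can be driven along any path allowed by the angular momentum and the secular energy. This holds for every sufficiently small size $\eps$ of the masses, in a time of the optimal order $1/\eps$.
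\end{abstract}
\maketitle

\section{Introduction}

The Nekhoroshev theorem with degenerate variables \cite{Ne,Ni,X1} shows that the semi-major axes of a planetary system hardly move over exponentially long times. It gives no information on the degenerate variables themselves, which are the eccentricities and inclinations. These are kept small by the conservation of angular momentum. The secular theory of Lagrange and Laplace predicts much more, namely that they are superpositions of normal modes with constant amplitudes. KAM theory confirms this on a set of positive measure near circular coplanar motions \cite{A1,F,CP1}. Arnold \cite{A2} conjectured that diffusion nevertheless occurs in the three-body problem.

In this paper we prove diffusion in the very domain of these stability theorems. We consider a Sun of mass $1$ and $n\ge2$ planets of masses $\eps m_1,\dots,\eps m_n$ in $\R^3$. With heliocentric positions and rescaled momenta, the Hamiltonian is
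\begin{equation}\label{eq:H}
H=H_0+\eps H_1=\sum_j\Big(\frac{|p_j|^2}{2m_j}-\frac{m_j}{|x_j|}\Big)
+\eps\Big(\frac12\Big|\sum_jp_j\Big|^2-\sum_{i<j}\frac{m_im_j}{|x_i-x_j|}\Big).
\end{equation}
Let $a_j,e_j,\iota_j,\lambda_j,\varpi_j,\Omega_j$ be the semi-major axis, eccentricity, inclination, mean longitude, longitude of perihelion and longitude of node of the $j$-th ellipse of $H_0$. We assume $a_1<\dots<a_n$. With $G_j=m_j\sqrt{a_j(1-e_j^2)}$, the Poincar\'e variables are
\[
\Lambda_j=m_j\sqrt{a_j},\quad \lambda_j,\quad
\xi_j=\sqrt{\Lambda_j-G_j}\,e^{i\varpi_j},\quad
\zeta_j=\sqrt{G_j(1-\cos\iota_j)}\,e^{i\Omega_j}.
\]
Put $z=(\xi,\zeta)\in\C^{2n}$. Then $H_0=-\sum m_j^3/(2\Lambda_j^2)$, and $H_1(\Lambda,\lambda,z)$ is real analytic for small $z$. The vertical angular momentum is $\sum\Lambda_j-|z|^2$.

The statement uses the following classical objects (see \cite[Chapter 7]{MD}).

\begin{Def}\label{def:Q}
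\begin{enumerate}
\item Let $\be_j=\sqrt{2/\Lambda_j}\,\xi_j$ and $\bi_j=\sqrt{2/\Lambda_j}\,\zeta_j$. The \emph{secular energy} $Q$ is the quadratic part in $z$ of the average of $-H_1$ over $\lambda$:
\[
Q(z)=\frac12\sum_{i<j}m_im_j\Big(c_{ij}\big(|\be_i|^2+|\be_j|^2-|\bi_i-\bi_j|^2\big)-2c'_{ij}\re\be_i\bar\be_j\Big).
\]
Here $c_{ij}=\frac{a_i}{4a_j^2}b_{3/2}^{(1)}(a_i/a_j)$ and $c'_{ij}=\frac{a_i}{4a_j^2}b_{3/2}^{(2)}(a_i/a_j)$ are given by Laplace coefficients, and $0<c'_{ij}<c_{ij}$.
\item $\cL=\{z:\sum\sqrt{\Lambda_j}\,\zeta_j=0\}$. To first order, this condition says that the total angular momentum is vertical.
\item For $w\in\cL$, we write $\T w=\{e^{i\phi}w:\phi\in\R\}$ for its orbit under rotations about the vertical axis.
\end{enumerate}
\end{Def}

Here is a short form of the main result. The full form is in Section \ref{s:full}.

\begin{Thm}\label{thm:simple}
Let $n\geq2$. The following holds for all $(m_1,\dots,m_n)\in\R_+^n$ outside a countable union of algebraic hypersurfaces.

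Take any semi-major axes $a=(a_1,\dots,a_n)$, any $\dt>0$, and any $w,w'\in\cL$ with
\[|w|=|w'|=1,\qquad Q(w)=Q(w').\]
For every sufficiently small $\eta>0$ there are $S,\eps_0>0$ such that, for every $0<\eps<\eps_0$, the system \eqref{eq:H} has a solution on an interval $[0,t_*]$, $t_*\le S/\eps$, with
\[
|z(0)-\eta w|<\dt\eta,\qquad \operatorname{dist}(z(t_*),\eta\T w')<\dt\eta .
\]
On the whole interval, $|z(t)|<2\eta$ and $|a(t)-a|<\dt$.
\end{Thm}

Thus the mode amplitudes change by an amount which is comparable to their size and independent of $\eps$.

The orbits stay near one mean motion resonance of the first two planets, whose order may be arbitrarily high. There the system is a fast pendulum, whose strength is modulated by the secular motion. We hold the pendulum at its unstable equilibrium, release it at a chosen moment, and catch it when it returns to the separatrix. Each such cycle changes the amplitudes by an amount independent of $\eps$. No exponentially small quantity has to be estimated.

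Section \ref{s:full} contains the full statement and the comparison with earlier work. Section \ref{s:normal} gives the resonant normal form. In Section \ref{s:limit} we describe the limit $\eps\to0$ and state a shadowing theorem, which is proved in Section \ref{s:shadow}. In Section \ref{s:local} we show that near any Laplace--Lagrange torus the limit system can drift in every allowed direction. Section \ref{s:global} puts these local steps together. Two appendices verify the nondegeneracy conditions.

\section{The full statement of the main theorem and discussion}\label{s:full}

The form $Q$ is Hermitian. Let $d=2n-1$, and choose unitary coordinates $w_1,\dots,w_d$ on $\cL$ in which
\[Q=\om\cdot I,\qquad I_j=|w_j|^2.\]
The first $n$ coordinates are combinations of the $\xi_j$ (the \emph{horizontal modes}), and the others are combinations of the $\zeta_j$ (the \emph{vertical modes}). We call the $I_j$ the \emph{amplitudes}, and extend them to $\C^{2n}$ by orthogonal projection. Write $\one=(1,\dots,1)\in\R^d$.

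\begin{Thm}\label{thm:main}
Let $n\ge2$. There are a countable dense set $\cS$ of semi-major axes, each with an integer $q\geq3$ attached to it, and a countable union $\mathcal N\subset\R_+^n$ of algebraic hypersurfaces, with the following property.

Let $m\notin\mathcal N$, $a\in\cS$, $\min\om_j<g<\max\om_j$ and $\dt>0$. Let $w^0,\dots,w^N$ be any points of
\[\Sigma_g=\{w\in\cL:\ |w|=1,\ Q(w)=g\}.\]
Then there are $C,\eta_0>0$ such that for $0<\eta<\eta_0$ and $0<\eps<\eps_0(\eta)$ there are a solution of \eqref{eq:H} and times
\[0=t_0<t_1<\dots<t_N\le C\eta^{2-q}\eps^{-1}\]
for which
\begin{itemize}
\item $\operatorname{dist}(z(t_j)/\eta,\T w^j)<\dt$ for every $j$;
\item on $[t_j,t_{j+1}]$, the vector $I(z(t)/\eta)$ stays within $\dt$ of the segment from $I(w^j)$ to $I(w^{j+1})$;
\item on $[0,t_N]$, $|z(t)|<2\eta$ and $|a(t)-a|\le C\sqrt\eps$.
\end{itemize}
The same holds in the planar problem, with $\cL=\{\zeta=0\}$ and $d=n$.
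\end{Thm}

In particular the amplitudes can follow any path in the polytope
\[\{I\in\R^d:\ I_j\ge0,\ \one\cdot I=1,\ \om\cdot I=g\},\]
and a single orbit can be $\dt$-dense in $\Sigma_g$ modulo rotations. The polytope has dimension $d-2$. So there is diffusion for $n\geq2$ planets in space and for $n\ge3$ planets in the plane. The dependence of the time on $\eps$ is optimal, because $\dot z=O(\eps)$.

\begin{Rk}[The three-body problem]
For $n=2$ the frequencies satisfy $0<\om_1<\om_2$ and $\om_3=-\om_1-\om_2$. The theorem leads from $I=(1,0,0)$ to
\[I=\Big(0,\ \frac{2\om_1+\om_2}{\om_1+2\om_2},\ \frac{\om_2-\om_1}{\om_1+2\om_2}\Big).\]
So a system as nearly flat as we like acquires a mutual inclination of the order of its eccentricities. If $m_2\ll m_1$, almost all of $|z|^2$ passes from the heavy planet to the light one.
\end{Rk}

We now compare with earlier results. Away from mean motion resonances, the amplitudes are stable for times $\eps^{-1}\eta^{-s}$ with $s$ arbitrary, under the hypotheses of \cite{CP2}; see also \cite{P}. Theorem \ref{thm:main} shows that such a statement fails on every open set of semi-major axes if the resonances are not removed.

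Diffusion along the $3{:}1$ and $1{:}7$ resonances of the restricted elliptic problem is obtained in \cite{FGKR}, and its stochastic behavior is studied in \cite{GKMR}. These works use a fixed mass ratio, large eccentricities and numerically checked hypotheses. Other restricted problems are treated in \cite{DKRS,X2}. A computer-assisted result for the full three-body problem is in \cite{CG}. The closest work is that of Clarke, F\'ejoz and Guardia \cite{CFG1}. They prove large drift of eccentricity and inclination for three planets, in a time of order $\eps^{-2}$, when the semi-major axes are widely separated and the two inner orbits are almost perpendicular. In \cite{CFG2} they obtain drift of a semi-major axis outside the scope of Nekhoroshev theory. Our drift is smaller than theirs, but it takes place near circular coplanar motions, near arbitrary semi-major axes, and already for two planets.

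Our orbits do not show drift of the semi-major axes, and we do not prove Herman's conjecture on wandering domains \cite{H}. The two constraints defining $\Sigma_g$ are necessary near the resonances that we use (Remark \ref{rk:sharp}). We make no claim that $Q$ is conserved at multiple resonances.

The adiabatic description of a mean motion resonance, with its separatrix crossings, is due to Wisdom \cite{W} and Neishtadt \cite{Nei}. The idea of steering slow variables by switching between fast motions appears in \cite{GT,BG}, where the frozen fast system is chaotic. Ours is integrable. Orbits near the separatrix of a slowly varying system are constructed, for instance, in \cite{FMT,Bo}, and our shooting argument is in the spirit of \cite{HM}.

\section{Normal form}\label{s:normal}

Let $\nu_j=a_j^{-3/2}$ be the mean motions.

\begin{Def}\label{def:res}
The vector $a$ is \emph{simply resonant of order $q$} if the following holds. There is $k=(-k_1,k_2,0,\dots,0)$, with $k_1,k_2$ coprime, $k_1\ge2$ and $q=k_2-k_1\ge3$, such that $k\cdot\nu=0$. Moreover $|l\cdot\nu|\ge c|l|^{-\sigma}$ for some $c,\sigma>0$ and all $l\in\Z^n\setminus\Z k$.
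\end{Def}

Fix such an $a$, with actions $\Lambda^*$, and put $\psi=k\cdot\lambda$. Let $R(\psi,z)$ be the sum of the harmonics of $-H_1(\Lambda^*,\lambda,z)$ that belong to $\Z k$. For a real function $U$ of $z$, write $X_U=i\,\pt_{\bar z}U$. Throughout, $z$ stays in a small ball.

\begin{Prop}\label{prop:nf}
Let $\kappa=-k\cdot H_0''(\Lambda^*)k>0$ and $h=\sqrt{\eps/\kappa}$. Introduce the \emph{slow time} $s=\eps t$ and the \emph{fast time} $\tau=s/h$. There is a change of variables, $O(\eps)$-close to the identity in $(\Lambda,z)$, with the following property. On bounded intervals of $s$, solutions starting with $\Lambda=\Lambda^*-hy(0)k$, $y(0)=O(1)$, satisfy $\Lambda=\Lambda^*-hyk+O(h^2)$ and
\begin{equation}\label{eq:sf}
\frac{d\psi}{d\tau}=\pt_yF+O(h^2),\quad
\frac{dy}{d\tau}=-\pt_\psi F+O(h^2),\quad
\frac{dz}{d\tau}=hX_R+O(h^2),
\end{equation}
where $F=\frac12y^2+R(\psi,z)+hK(\psi,y,z)$ and $K$ is analytic. Along such a solution, $F$ varies by $O(h)$.
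\end{Prop}

\begin{proof}
Put $\Lambda=\Lambda^*+\sqrt\eps P$. Up to a constant,
\[H=\sqrt\eps\,\nu\cdot P+\eps\big(\tfrac12P\cdot H_0''P+H_1(\Lambda^*,\lambda,z)\big)+O(\eps^{3/2}),\]
and the $(P,\lambda)$ part of the Poisson bracket acquires a factor $\eps^{-1/2}$. Apply the Lie transform generated by $\eps\chi_1+\eps^{3/2}\chi_2$. The equations for $\chi_1,\chi_2$ prescribe $\nu\cdot\pt_\lambda\chi_j$, and Definition \ref{def:res} allows us to remove all harmonics outside $\Z k$. For bounded $P$ we get
\[H=\sqrt\eps\,\nu\cdot P+\eps\big(\tfrac12P\cdot H_0''P-R\big)+\eps^{3/2}\widetilde K(P,\psi,z)+O(\eps^2),\]
with the same estimate for the derivatives of the remainder.

Write $P=-yk/\sqrt\kappa+P^\perp$, where $k\cdot H_0''P^\perp=0$. Then $dP^\perp/dt=O(\eps^{3/2})$, so $P^\perp=O(h)$. Replacing $P^\perp$ by $0$ in $\widetilde K$ gives \eqref{eq:sf}, with $K=-\sqrt\kappa\,\widetilde K$. Since $\pt_zR\cdot X_R=0$, we have $dF/d\tau=O(h^2)$. In particular $y$ stays bounded.
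\end{proof}

A rotation by $\phi$ about the vertical axis sends $(\psi,z)$ to $(\psi+q\phi,e^{i\phi}z)$. Hence
\begin{equation}\label{eq:R}
R=\bar R(z)+2\re\big(f(z)e^{-i\psi}\big)+O(|z|^{q+2}),\qquad \bar R=\bar R(0)+Q+O(|z|^4),
\end{equation}
where $\bar R$ is the average of $R$ and $f$ is a holomorphic homogeneous polynomial of degree $q$. The next lemma contains all that we use about the Newtonian interaction. It is proved in the appendices.

\begin{Lm}\label{lm:nondeg}
There are a countable dense set $\cS$ of simply resonant vectors and a countable union $\mathcal N$ of algebraic hypersurfaces such that, for $a\in\cS$ and $m\notin\mathcal N$:
\begin{enumerate}
\item[(N1)] $l\cdot\om\neq0$ for all $l\in\Z^d\setminus\{0\}$ with $l\cdot\one=0$;
\item[(N2)] if $v\in\R^d$ and $v\cdot\alpha$ takes the same value for all monomials $w^\alpha$ occurring in $f|_\cL$, then $v\in\R\one$.
\end{enumerate}
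\end{Lm}

\section{The limit system: rides and flights}\label{s:limit}

For frozen $z$ and $h=0$, the pair $(\psi,y)$ moves as a pendulum with energy $\frac12y^2+R(\psi,z)$. The averaged equation for $z$ is continuous at the separatrix but not Lipschitz there, and its solutions branch. We shall see that true orbits realize any finite sequence of nondegenerate choices among the branches.

\subsection{The averaged equation}
Call $z$ \emph{regular} if $R(\cdot,z)$ has exactly two critical points, both nondegenerate. Put
\[R_*(z)=\max_\psi R,\qquad J(E,z)=\int_0^{2\pi}\sqrt{2(E+R_*-R)_+}\,d\psi,\qquad T=\pt_EJ.\]
So $E$ is the energy measured from the separatrix. The number $T$ is the duration of one \emph{loop}, which means a full turn if $E>0$ and half an oscillation if $E<0$. Let
\[A(z)=J(0,z),\qquad A'=dA(X_{R_*}).\]
The first is the area under the separatrix. The second is defined at regular points.

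Fix a value $\cE$ of the pendulum energy. Let $\mathcal U$ be the open set of points $z$ such that either $R_*(z)<\cE$, or $z$ is regular and $\min_\psi R<\cE$. For $z\in\mathcal U$, all invariant probability measures of the pendulum at energy $\cE$ give $X_R$ the same average. Call it $V(z)$. The field $V$ is continuous, and it is analytic where $E=\cE-R_*(z)\ne0$. On the set
\[M=\{z\text{ regular}:\ R_*(z)=\cE\}\]
the only invariant measure sits at the saddle, so $V=X_{R_*}$ there.

\begin{Lm}\label{lm:avg}
Take a sequence of solutions of \eqref{eq:sf} with $h\to0$ and $F\to\cE$, such that $z$ stays in a compact subset of $\mathcal U$ on a bounded interval of slow time. Then a subsequence of the curves $z(s)$ converges uniformly to a solution of
\begin{equation}\label{eq:lim}
dz/ds=V(z).
\end{equation}
\end{Lm}

\begin{proof}
The curves are uniformly Lipschitz. The averages of $X_R$ over pendulum orbits of energy $\cE$ and length $L$ converge to $V$ as $L\to\infty$, locally uniformly in $\mathcal U$. Otherwise a weak limit would give an invariant measure with a different average. Now cut the solution into pieces of fast length $L$, let $h\to0$, and then let $L\to\infty$.
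\end{proof}

\subsection{Branching}
A \emph{ride} is a solution of \eqref{eq:lim} inside $M$, that is, an orbit of $X_{R_*}$. A \emph{flight} is a solution on an interval $[s_0,s_1]$ which lies in $M$ exactly at the two ends and has $A'\ne0$ at both.

Off $M$, the field $V$ is proportional to the Hamiltonian field of $J(\cE-R_*(z),z)$. So $J$ is constant along a flight, and $E$ has the sign of $J-A(z)$. We attach to a flight the number
\[\Theta=\int_{s_0}^{s_1}\frac{ds}{T}.\]
The pendulum should make about $\Theta/h$ loops during the flight.

\begin{Lm}\label{lm:flight}
Through a point of $M$ with $A'\ne0$ there is, locally, exactly one solution of \eqref{eq:lim} that has $E\ne0$ for small positive times. On it, $E$ has the sign of $-A'$. If this solution is a flight, then so are those starting at nearby points of $M$. They depend continuously on the starting point, and $\Theta$ depends on it analytically.
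\end{Lm}

\begin{proof}
Near a regular point, $V=X_{R_*}-X_J/T$, where $J$ is differentiated at fixed $E$. Let $D=\pt_zJ\cdot X_{R_*}$, so that $D=A'$ at $E=0$. Then $dE/ds=-D/T$. With $E$ as the independent variable,
\[\frac{dz}{dE}=\frac{X_J-TX_{R_*}}{D},\qquad \frac{ds}{dE}=-\frac TD,\qquad \frac{d\Theta}{dE}=-\frac1D.\]
Near the maximum of $R$, use an analytic Morse coordinate $x$ with $R_*-R=x^2$. Up to an analytic function, $J$ equals $\int_{|x|\le x_0}\sqrt{2(E+x^2)_+}\,\pt_x\psi(x,z)\,dx$. So for small real $E\neq0$ the right-hand sides above extend holomorphically to a fixed complex neighborhood in the real coordinates of $z$. They are $O(\log(1/|E|))$ there, and this bound is integrable. Picard iteration gives existence, uniqueness and analytic dependence up to $E=0$. This applies at both ends of a flight, and $V$ is analytic in between.
\end{proof}

\begin{Def}
A solution $Z:[0,S]\to\mathcal U$ of \eqref{eq:lim} is \emph{admissible} if it consists of finitely many alternating rides and flights of positive length, begins and ends with a ride, and each flight satisfies the following condition. When the preceding ride is prolonged and the start of the flight is moved along it, the analytic function $\Theta$ is not constant.
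\end{Def}

\begin{Thm}[Shadowing]\label{thm:shadow}
Let $Z$ be admissible and $\gamma>0$. For every sufficiently small $\eps$ there is a solution of \eqref{eq:H} with
\[|z(t)-Z(\eps t)|<\gamma,\qquad \Lambda(t)=\Lambda^*+O(\sqrt\eps),\qquad 0\le t\le S/\eps.\]
\end{Thm}

\section{Proof of the shadowing Theorem \ref{thm:shadow}}\label{s:shadow}

We work in the variables of Proposition \ref{prop:nf}, with continuous one-parameter families of true solutions. We first describe the motion near the separatrix. Then we show how to carry a family along a ride and along a flight, each time passing to a subinterval of parameters.

\subsection{Motion near the separatrix}
Let $z$ range over a compact neighborhood of the rides of $Z$ which consists of regular points. The function $F(\cdot,\cdot,z)$ has a saddle $(\psi_h(z),y_h(z))$. In this section
\[E=F(\psi,y,z)-F(\psi_h(z),y_h(z),z).\]
The \emph{strip} is the set $|\psi-\psi_h(z)|\le r$, with $\psi$ taken modulo $2\pi$.

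\begin{Lm}\label{lm:sep}
There is $C_0$ such that, for every small $r$, there is $E_0>0$ with the following properties. They hold for small $h$, as long as $|E|\le E_0$. Put $E_h=C_0rh$.
\begin{enumerate}
\item[(a)] Solutions cross the boundary of the strip transversally.
\item[(b)] During a stay in the strip, $E$ varies by at most $E_h/2$. If the stay lasts longer than $C_0\log(1/h)$ in fast time, then $|E|\le E_h$ throughout.
\item[(c)] If $|E|>E_h$ on entry, the stay lasts $O(\log(1/|E|))$. The solution leaves through the opposite side if $E>0$, and through the same side if $E<0$.
\item[(d)] The passage from an exit to the next entry takes a bounded fast time. It changes $E$ by $-hA'(z)$, up to an error of at most $E_h$.
\end{enumerate}
\end{Lm}

\begin{proof}
Let $\rho$ be the distance to the saddle, and take $E_0\le r^3$. Then $\rho=O(r)$ in the strip, and $|y|\geq cr$ on its boundary. This gives (a).

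All first derivatives of $E$, including those in $z$, vanish at the saddle. So \eqref{eq:sf} gives
\begin{equation}\label{eq:Edot}
\Big|\frac{dE}{d\tau}\Big|\le Ch\rho,\qquad
\frac{dE}{d\tau}=h\,\pt_z(R-R_*)\cdot X_{R_*}+O(h^2).
\end{equation}
In the second formula we used $\pt_z(R-R_*)\cdot X_{R-R_*}=0$.

In linear unstable and stable coordinates at the saddle, the motion in the strip satisfies $du_\pm/d\tau=\pm\sigma(z)u_\pm+O(r\rho+h)$, with $\sigma(z)\ge c>0$. Integrate $u_-$ forward and $u_+$ backward. For small $r$, on a stay $[\tau_0,\tau_1]$ we get
\begin{equation}\label{eq:rho}
\rho(\tau)\le C\big(re^{-c(\tau-\tau_0)}+re^{-c(\tau_1-\tau)}+h\big).
\end{equation}
At times further than $c^{-1}\log(1/h)$ from both ends, $\rho=O(h)$ and hence $E=O(h^2)$. On the rest of the stay, $E$ varies by $O(rh+h^2\log(1/h))$, by \eqref{eq:Edot}. This proves (b).

In case (c), $E$ keeps its sign and its order of magnitude. The bound on the duration follows from \eqref{eq:rho} at the midpoint, since $\rho^2\ge c|E|\gg h^2$. The part of the strip where $E>0$ has an upper and a lower component. The part where $E<0$ has a left and a right component. This determines the exit side.

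For (d), integrate the second formula in \eqref{eq:Edot}. Its main term, integrated along a whole separatrix, equals $-hA'$. The portion inside the strip contributes $O(rh)$. Outside the strip, the solution is as close to the separatrix as we like once $E_0$ and $h$ are small.
\end{proof}

Fix $r$ so small that $|A'|\ge10C_0r$ near the ends of all flights of $Z$. Near such an end, from one entry to the next, $E$ changes in the direction of $-A'$ by at least $8E_h$. Combining this with (c) and summing, we obtain for small $\beta$:
\begin{equation}\label{eq:cross}
\begin{gathered}
\text{the passage between $|E|>E_h$ and $|E|=\beta$, in either direction,}\\
\text{takes $O(\beta/h)$ loops and a slow time $O(\beta\log(1/\beta))$.}
\end{gathered}
\end{equation}

\begin{Def}
A \emph{pencil at time $s$ of accuracy $\gamma$} is a continuous family of solutions, parametrized by a closed interval, such that:
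\begin{itemize}
\item every member has $F=\cE+O(h)$ and $|z-Z|\le\gamma$ on $[0,s]$;
\item at time $s$ every member is in the strip and has $|E|\le E_h$;
\item at time $s$ the two end members are leaving the strip, through opposite sides.
\end{itemize}
\end{Def}

At $s=0$, take $z=Z(0)$ and let $(\psi,y)$ run over the local unstable manifold of the saddle. This is a pencil. We prove by induction that at the end of each ride, for every $\gamma>0$, pencils of accuracy $\gamma$ exist for all small $h$. For the last ride this is the theorem.

\subsection{Following a ride}
Take a pencil at a time $s'$ of a ride, and a later time $s''$ of the same ride. Consider the members whose first exit after $s'$ occurs by time $s''$. Those leaving to the left and those leaving to the right form two disjoint nonempty closed sets. So there is a parameter interval with one end in each set and with interior in neither. By (a), its end members leave exactly at $s''$.

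All members of this interval stay in the strip during $[s',s'']$. By \eqref{eq:rho}, their $z$ components follow orbits of $X_{R_*}$ up to $O(h)$. Using (b), we get a pencil at $s''$ of accuracy $O(\gamma+h)$.

\subsection{Following a flight}
Let $[s_0,s_1]$ be a flight of $Z$, and let $\varsigma$ be the sign of $E$ on it. Fix a small $\kappa_1>0$ and put $s_2=s_1+\kappa_1$. We construct a pencil at $s_2$ whose accuracy tends to zero with $\kappa_1$. Together with the previous step, this completes the induction.

\subsubsection*{Release}
For $s$ slightly larger than $s_0$, let $Z_s$ be the flight that leaves the prolonged ride at time $s$, and let $\Theta(s)$ be its number. By admissibility, there are $s_0<s_a<s_b$, as close to $s_0$ as we like, with $\Theta(s_a)\ne\Theta(s_b)$. We choose them after $\kappa_1$. Then we take a pencil at $s_0$ of very small accuracy $\gamma$, and finally $h$ small.

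The first exit time, truncated at $s_b$, is continuous on the pencil. It equals $s_0$ at the ends, and it reaches $s_b$ by the previous step. So there is a subfamily whose members all leave to the right at times in $[s_a,s_b]$, with the two end members leaving at $s_a$ and $s_b$.

At this exit $|E|\le E_h$, so at the next entry $\varsigma E\geq8E_h$. By \eqref{eq:cross}, any limit of these solutions as $\gamma,h\to0$ leaves $M$ immediately after the exit time. Lemmas \ref{lm:avg} and \ref{lm:flight} show that a member released at time $s$ is uniformly close to $Z_s$ until the end of that flight. Since $dz/ds$ and $dE/ds$ are bounded, all members stay close to $Z$ up to time $s_2$, and Lemma \ref{lm:sep} applies on $[s_1-\kappa_1,s_2]$.

\subsubsection*{Counting loops}
Consider the stays in the strip after time $s_1-\kappa_1$. Call an exit \emph{forward} if it is the one that (c) prescribes for $\varsigma E>0$, and \emph{backward} otherwise. Up to the first backward exit, number each stay by the number of loops made since the release. For $\varsigma>0$ this number is read from the lift of $\psi$ to $\R$. For $\varsigma<0$ it counts passages through the minimum of $R$, which are transversal. In both cases it is locally constant in the parameter.

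Call \emph{critical} the first of these stays that begins with $\varsigma E\le E_h$. Earlier stays are short and end with a forward exit. If the critical stay ends with a forward exit, the next one begins with $\varsigma E\le-7E_h$, so it is short and ends with a backward exit.

Let $N_c$ be the number of the critical stay of a member released at time $s$. As $\gamma,h\to0$, the beginning of this stay converges to the end time of $Z_s$, and $hN_c\to\Theta(s)$. Indeed, where $|E|\ge\beta$ each loop takes a slow time $h(T+o(1))$, and the two remaining pieces are controlled by \eqref{eq:cross}. We may therefore assume the following.
\begin{itemize}
\item Every critical stay begins before $s_1+\kappa_1/4$.
\item There is an integer $N$ such that one end member has $N_c>N$ and the other has $N_c<N-1$.
\item At time $s_1-\kappa_1$, every member has made fewer than $N-1$ loops.
\end{itemize}

\subsubsection*{Capture}
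Let $\mathcal P$ be the set of members that make forward exits from all stays up to and including the $N$-th, by time $s_2$. It is closed. It contains one end member and not the other. Starting from the end in $\mathcal P$, let $p$ be the last parameter in $\mathcal P$. By transversality, the member $p$ leaves its $N$-th stay exactly at $s_2$. Since this exit is forward, $N\le N_c$. So this stay began before $s_1+\kappa_1/4$.

Let $[p,p']$ be the largest parameter interval, in the direction of the other end, whose members are in their $N$-th stay throughout $[s_1+\kappa_1/2,s_2]$. For each of them this stay is long. By (b) it is the critical one, and so it began before $s_1+\kappa_1/4$. In particular $p'$ is not the end member with $N_c<N-1$.

The only obstacle to enlarging the interval is therefore that $p'$ leaves the strip at time $s_2$. Suppose this exit were forward. The members just beyond $p'$ are not in $\mathcal P$, so they would leave after $s_2$, contrary to maximality. Hence the exit is backward, and $p$ and $p'$ leave through opposite sides. Thus $[p,p']$ is a pencil at $s_2$. This completes the proof of Theorem \ref{thm:shadow}. \qed

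\section{Local drift: drift near a Laplace--Lagrange torus}\label{s:local}

From now on $a\in\cS$ and $m\notin\mathcal N$. The parameter $\eps$ has disappeared, and we study \eqref{eq:lim} for $|z|$ of order $\eta$.

\subsection{Small eccentricities and inclinations}
A rotation of $\R^3$ acts on $z$ and shifts $\psi$ by an amount that depends only on $z$. So $\bar R$, $R_*$ and $J$ are rotation invariant, and \eqref{eq:lim} preserves the angular momentum. It therefore preserves $|z|$ and the set where the angular momentum is vertical. Near $0$ this set is a symplectic submanifold tangent to $\cL$, and we restrict to it.

Choose Darboux coordinates on it which are tangent to the identity and equivariant under $z\mapsto e^{i\phi}z$. Only monomials $w^\alpha\bar w^{\alpha'}$ with $|\alpha|=|\alpha'|$ occur in $\bar R$. So by (N1) we may assume that $\bar R$ is in Birkhoff normal form up to order $q$. After scaling these coordinates by $\eta$, we have $z=\eta w+O(\eta^3)$ and
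\begin{equation}\label{eq:scaled}
R=\bar R(0)+\eta^2N_\eta(I)+\eta^q\Big(2\re\big(f(w)e^{-i\psi}\big)+O(\eta)\Big),\qquad N_\eta=\om\cdot I+O(\eta^2).
\end{equation}
The estimates hold with derivatives. Put
\[w_j=\sqrt{I_j}\,e^{i\theta_j},\qquad B=2|f(w)|,\qquad \mu=\eta^{q-2}.\]

Fix $I$ with all $I_j>0$, and regard $B$ as a Lipschitz function of $\theta\in\T^d$. It is invariant under translations along $\one$, and $B^2$ is a trigonometric polynomial. By (N1), the flow $\theta\mapsto\theta+s\om$ is minimal and uniquely ergodic modulo these translations. We call its orbits \emph{lines}.

\begin{Lm}\label{lm:sym}
If $v\cdot\pt_\theta B^2\equiv0$, then $v\in\R\one$. In particular $B$ is not constant on any line.
\end{Lm}

\begin{proof}
Group the monomials $w^\alpha$ of $f$ by their weight $v\cdot\alpha$. Let $f_+$ and $f_-$ be the groups of largest and smallest weight. The part of $|f|^2$ of largest weight is $f_+\bar f_-\ne0$. Its weight must be zero, so all the weights are equal, and (N2) applies.
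\end{proof}

\begin{Def}
An \emph{excursion at level $b>0$} is a segment $[s_0,s_1]$ of a line such that $B=b$ and $dB/ds\neq0$ at both ends, and $B\ne b$ in between.
\end{Def}

Consider the pendulum $\frac12y^2+B\cos\psi$, and its orbit whose action $J$ equals the separatrix area $8\sqrt b$ of the pendulum of strength $b$. By scaling, the time average of $\cos\psi$ on this orbit has the form $\varphi(B/b)$. The function $\varphi$ is continuous, $|\varphi|\le1$, and
\begin{equation}\label{eq:phi}
\varphi(1)=1,\qquad \varphi(x)<1\ \text{ for }x\ne1.
\end{equation}
The \emph{gain} of an excursion is the vector
\[G=\int_{s_0}^{s_1}\big(1-\varphi(B/b)\big)\,\pt_\theta B\,ds.\]

\begin{Def}
A \emph{plan} from $w$ consists of a time $S$ and finitely many disjoint excursions in $(0,S)$ of the line through $w$, such that $B>0$ on the rest of $[0,S]$. Its \emph{displacement} is
\[\Delta=-\int_0^S\pt_\theta B\,ds+\sum G .\]
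\end{Def}

\begin{Lm}\label{lm:plan}
Fix a plan from $w$ and $\gamma>0$. For $\tilde w$ near $w$ and $\eta$ small, there is an admissible trajectory on $[0,S]$ which starts at $\tilde w$, stays within $\gamma$ of the line, and satisfies
\[|I(S)-I(0)-\mu\Delta|\le\gamma\mu .\]
\end{Lm}

\begin{proof}
Let $\cE$ be the value of $R_*$ at the starting point. Begin with a ride, and start a flight at the initial time of each excursion. All limits below are taken as $\eta\to0$ and $\tilde w\to w$.

By \eqref{eq:scaled}, the trajectory converges to the line in $C^1$. Points where $B$ is bounded below are regular for small $\eta$. The function $\eta^{-q/2}A$ converges to $8\sqrt B$, uniformly everywhere and in $C^1$ where $B$ is bounded below. A flight lasts until $A$ returns to its initial value. So each flight stays in $\mathcal U$, has $A'\ne0$ at both ends, and ends near the end of its excursion.

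We have $dI/ds=-\eta^{-2}\langle\pt_\theta R\rangle$, where the brackets denote the pendulum average. Hence $\mu^{-1}dI/ds$ is bounded. It converges to $-\pt_\theta B$ on rides, and to $-\varphi(B/b)\pt_\theta B$ on flights, away from the finitely many zeros of $B$. This gives the estimate.

It remains to check that $\Theta$ is not constant. Let the starting time of a flight vary in a small fixed interval. Then $\eta^{-q/2}\Theta$ converges to $\int ds/T$, computed for the cosine pendulum over an excursion whose level $b$ varies. This integral is strictly monotone in $b$. Indeed, if $B<b$ on the excursion, then both the interval and the rotation frequency increase with $b$. If $B>b$, then both the interval and the oscillation frequency decrease. So the analytic function $\Theta$ is not constant for small $\eta$.
\end{proof}

\subsection{Excursions with positive gain}
The next proposition says that nothing obstructs the drift except the two conservation laws.

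\begin{Prop}\label{prop:gain}
Let $v\in\R^d\setminus\operatorname{span}(\one,\om)$. Then some excursion has $v\cdot G>0$.
\end{Prop}

\begin{proof}
Suppose that $v\cdot G\le0$ for all excursions. Write $\pt_v=v\cdot\pt_\theta$ and $\pt_\om=\om\cdot\pt_\theta$.

\emph{Step 1: all excursions have $v\cdot G=0$.}
Let $b\in(\min B,\max B)$ be a regular value of $B$; this excludes finitely many values. The function equal to $(1-\varphi(B/b))\pt_vB$ on $\{B<b\}$ and to zero elsewhere is the derivative along $v$ of a Lipschitz function. So its integral over $\T^d$ vanishes.

By minimality and Sard's theorem, $\{B<b\}$ is covered by excursions up to a null set. Hence $v\cdot G$ has integral zero with respect to the flux of $\om$ through $\{B=b,\ \pt_\om B<0\}$. Excursions persist under small changes of the starting point, and their gains vary continuously. So $v\cdot G=0$ for all excursions in $\{B\le b\}$. The same argument applies to $\{B\geq b\}$. The excluded levels follow by continuity.

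\emph{Step 2: the ratio $u=\pt_vB/\pt_\om B$ takes the same value at the two ends of every excursion.}
Consider an excursion with $B\le b$; the other case is symmetric. We use induction on the number of critical points of $s\mapsto B^2$ inside it. For a noncritical level $c\le b$, let $D(c)$ be the sum of $u(\text{end})-u(\text{start})$ over the excursions in $\{B\le c\}$ at level $c$ that it contains. Then $D$ is integrable, because $\pt_vB$ is bounded.

Let $b_*\geq0$ be the largest value of $B$ at a critical point inside the excursion. By induction, $D=0$ almost everywhere on $(0,b_*)$. For each $b'\in(b_*,b]$ our excursion contains exactly one excursion at level $b'$. Step 1 and a change of variables give
\[0=\int_{b_*}^{b'}\big(1-\varphi(c/b')\big)D(c)\,dc .\]
Along a line, $B^2$ is analytic and $u$ is meromorphic. So $D$ is analytic on $(b_*,b]$ and has a Puiseux expansion at $b_*$. If it were not identically zero, it would have a strict sign just above $b_*$. By \eqref{eq:phi} this contradicts the last identity. Hence $D(b)=0$.

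\emph{Step 3: $u$ is constant.}
Fix a line. All but countably many $b\in(\min B,\max B)$ are regular values of $B$, both on $\T^d$ and on the line. For such $b$, consecutive crossings of the level $b$ bound an excursion. By Step 2, $u$ has one value $u(b)$ at all the crossings.

The level set $\{B=b\}$ is a compact analytic hypersurface. By minimality, $\pt_\om B$ does not vanish identically on any of its components, and the crossings are dense in it modulo $\R\one$. Therefore $v-u(b)\om$ is tangent to the level set. So the linear flow in this direction is not minimal modulo $\R\one$. This means that
\[u(b)=\frac{l\cdot v}{l\cdot\om}\quad\text{for some }l\in\Z^d\setminus\{0\}\text{ with }l\cdot\one=0.\]
Thus the meromorphic function $u$ takes only countably many values on the line, and it is a constant $u_0$.

By density, $(v-u_0\om)\cdot\pt_\theta B^2\equiv0$. Lemma \ref{lm:sym} gives $v\in\operatorname{span}(\one,\om)$, a contradiction.
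\end{proof}

\begin{Thm}[Local drift]\label{thm:local}
Let $w$ have positive amplitudes and $B(w)>0$. Let $O$ be a nonempty open subset of its torus, invariant along $\one$. Then there is a plan from $w$ that ends in $O$. If $v\notin\operatorname{span}(\one,\om)$, the plan can be chosen with $v\cdot\Delta\ge2$.
\end{Thm}

\begin{proof}
By minimality, the line through $w$ visits $O$ at arbitrarily large times $S$ at which $B$ exceeds a fixed positive number. Let $b_0$ be smaller than this number and than $B(w)$, and not a critical value on the line. The excursions in $(0,S)$ at level $b_0$ with $B\le b_0$ form a plan. This proves the first claim.

For the second, take an excursion at some level $b$ with $v\cdot G>0$. Nearby excursions at that level, and their translates along $\one$, have $v\cdot G\geq c>0$. By unique ergodicity, for large $S$ the interval $(0,S)$ contains at least $c'S$ of them, and they are disjoint. Put them in the plan. Take $b_0<b$, and add those excursions from the first paragraph that are not contained in one of them.

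The function $\pt_\theta B$ is bounded, continuous outside the closed null set $\{B=0\}$, and has mean zero. So $\int_0^S\pt_\theta B\,ds=o(S)$. The total gain of the added excursions is at most a constant times the time spent in $\{B\le b_0\}$. For small $b_0$ and large $S$, it changes $v\cdot\Delta$ by less than $cc'S/2$. Hence $v\cdot\Delta\to\infty$ as $S\to\infty$.
\end{proof}

\section{Global drift: drift across the polytope}\label{s:global}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Move the points $w^j$ slightly in $\Sigma_g$, so that all their amplitudes are positive and $B(w^j)>0$. Decrease $\dt$ so that the closed $\dt$-neighborhood $\mathcal K$ of the polygon through the $I(w^j)$ lies in $(0,\infty)^d$. Choose $\beta>0$ smaller than all $B(w^j)$ and than $\min_{I\in\mathcal K}\max_\theta B$. Put
\[\mathcal W=\{w:\ I(w)\in\mathcal K,\ B(w)\ge\beta\},\qquad W=\{\one,\om\}^\perp\subset\R^d,\]
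and let $\pi$ be the orthogonal projection onto $W$.

Apply Theorem \ref{thm:local} and Lemma \ref{lm:plan} to each pair $(w,v)$, with $w\in\mathcal W$ and $v$ a unit vector of $W$. By compactness, finitely many plans suffice. So there is $C$ such that, for all small $\eta$ and all such pairs, some admissible trajectory from $w$ has duration at most $C$, ends in $\{B>\beta\}$, and satisfies
\begin{equation}\label{eq:step}
v\cdot\big(I_{\rm end}-I(w)\big)\ge\mu,\qquad |I-I(w)|\le C\mu\ \text{ throughout}.
\end{equation}
Such trajectories can be concatenated, since they begin and end with rides. Along any concatenation starting at $w^0$, $|z|$ is constant, and $R_*$ has the same value on all rides. By \eqref{eq:scaled},
\begin{equation}\label{eq:cons}
\one\cdot I=1+O(\eta),\qquad \om\cdot I=g+O(\eta),
\end{equation}
uniformly in the number of pieces.

Subdivide the polygon by points at distance at most $\dt/8$, including its vertices, and fix $0<\dt'<\dt/8$. Let $I^\sharp$ be the next subdivision point and $x=\pi(I^\sharp-I)$. While $|x|>\dt'/2$, apply \eqref{eq:step} with $v=x/|x|$. For small $\eta$, each step decreases $|x|$ by at least $\mu/2$. Hence, by \eqref{eq:cons}, $I$ stays within $\dt/2$ of $I^\sharp$ and comes within $\dt'$ of it after $O(1/\mu)$ steps.

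At a vertex $I(w^j)$ we also adjust the angles. By the first claim of Theorem \ref{thm:local}, from each point of $\mathcal W$ over $I(w^j)$ there is a plan that ends in $\{B>\beta\}$, within $\dt/4$ of $\T w^j$. By compactness and Lemma \ref{lm:plan}, finitely many of these plans serve all points of $\mathcal W$ with $|I-I(w^j)|\le\dt'$, provided $\dt'$ was chosen small enough. They change $I$ by $O(\mu)$.

We obtain an admissible trajectory of duration $O(1/\mu)=O(\eta^{2-q})$ which has the first two properties of the theorem with a margin. Now fix $\eta$, and apply Theorem \ref{thm:shadow} with $\gamma$ a small multiple of $\dt\eta$. The planar case is the same, with the variables $\zeta$ omitted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
On the unit sphere of $\cL$, the function $Q$ is not constant, and its local extrema are global. So its ranges on the $\dt/4$-balls around $w$ and $w'$ share an open interval. This persists when $a$ is replaced by a nearby point of $\cS$. Apply Theorem \ref{thm:main} there, with $N=1$ and with $\dt/4$ in place of $\dt$. Finally rotate the solution about the vertical axis to adjust $z(0)$.
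\end{proof}

\begin{Rk}\label{rk:sharp}
Consider any solution as in Proposition \ref{prop:nf} with $|z|=O(\eta)$, in the limit $\eps\to0$. Then $|z|$ and $\cE$ are conserved, and $\cE-\bar R\geq-C\eta^q$. Whenever $\cE-\bar R>C\eta^q$, the pendulum rotates. In that case $J$ is conserved, and $\cE-\bar R=J^2/(8\pi^2)+O(\eta^q)$. So $\bar R$ varies by $O(\eta^q)$, and $Q$ varies by $O(\eta^3)$. For these solutions and on this time scale, Theorem \ref{thm:main} therefore describes all possible changes of the amplitudes.
\end{Rk}

\appendix

\section{The resonant coefficient}\label{a:coef}

\begin{Lm}\label{lm:f}
The polynomial $f$ in \eqref{eq:R} has the form
\[f=m_1m_2\sum_{0\le p\le q/2}(\bi_1-\bi_2)^{2p}f_p(\be_1,\be_2).\]
Here $f_p$ is homogeneous of degree $q-2p$, with coefficients that depend only on $a_1$ and $a_2$. The polynomials $f_0$ and $f_1$ are not zero.
\end{Lm}

\begin{proof}
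The $j$-th harmonic of a Keplerian momentum is $O(|z|^{|j|-1})$. So $p_1\cdot p_2$ contributes to the coefficient of $e^{-i\psi}$ only in degree at least $k_1+k_2-2>q$. Thus $f$ comes from $m_1m_2/|x_1-x_2|$. It is even in $\bi$, by reflection in the horizontal plane.

An infinitesimal rotation about a horizontal axis changes each $\bi_j$ by a common constant plus $O(|z|^2)$. It changes $\be_j$ by $O(|z|^2)$ and $\lambda_j$ by $O(|z|)$. In the identity expressing the invariance of $R$, the terms of degree $q-1$ give $(\pt_{\bi_1}+\pt_{\bi_2})f=0$. This proves the stated form.

We show that $f_p(1,0)\ne0$ for $p=0,1$. Let planet $2$ move on the horizontal circle of radius $a_2$. Let planet $1$ have eccentricity $e$, inclination $\iota$ and $\varpi=\Omega=0$. Denote its radius by $r$ and its true anomaly by $\phi$. With $D^2=r^2+a_2^2-2ra_2\cos(\phi-\lambda_2)$,
\[\frac1{|x_1-x_2|}=\frac1D+\sin^2\frac\iota2\;\frac{ra_2\big(\cos(\phi+\lambda_2)-\cos(\phi-\lambda_2)\big)}{D^3}+O(\iota^4).\]
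The Fourier coefficients of $D^{-1}$ and $D^{-3}$ in $\phi-\lambda_2$ are nonzero power series in $r$ with nonnegative coefficients.

Let $\mathsf w$ be the exponential of $i$ times the eccentric anomaly, and let $\beta=e/2+O(e^3)$ be defined by $e=2\beta/(1+\beta^2)$. Then
\[r=a_1\frac{(1-\beta\mathsf w)(1-\beta/\mathsf w)}{1+\beta^2},\quad
e^{i\phi}=\mathsf w\,\frac{1-\beta/\mathsf w}{1-\beta\mathsf w},\quad
e^{i\lambda_1}=\mathsf w\exp\Big(\frac e2\Big(\frac1{\mathsf w}-\mathsf w\Big)\Big),\]
and $d\lambda_1=(r/a_1)\,d\mathsf w/(i\mathsf w)$. For $l=k_1+j$ with $j\ge0$, the coefficient of $e^{ik_1\lambda_1}$ in $r^Ne^{il\phi}$ is therefore
\[a_1^N(e/2)^j\,[x^j]\Big((1-x)^{N+l+1}\exp(-k_1x)\Big)+O(e^{j+2}),\]
where $[x^j]$ denotes a Taylor coefficient. This Taylor coefficient is nonzero and has the sign $(-1)^j$ for every $N\geq0$.

We need the coefficient of $e^{i(k_1\lambda_1-k_2\lambda_2)}$ in degree $q$. For $p=0$, it comes from the terms $r^Ne^{ik_2(\phi-\lambda_2)}$ of $D^{-1}$. For $p=1$, the terms containing $e^{-ik_2\lambda_2}$ have $l=k_2-2$, $k_2$ or $k_2+2$. Only $l=k_2-2$ contributes in order $e^{q-2}$, and it comes from $\cos(\phi+\lambda_2)$. In both cases all the contributions have the same sign.
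\end{proof}

\section{Proof of Lemma \ref{lm:nondeg}}\label{a:freq}

The linear secular equations are $d\be/ds=i\mathsf M'\be$ and $d\bi/ds=-i\mathsf M\bi$, where
\[(\mathsf M'\be)_i=\frac1{\sqrt{a_i}}\sum_{j\ne i}m_j(c_{ij}\be_i-c'_{ij}\be_j),\qquad
(\mathsf M\bi)_i=\frac1{\sqrt{a_i}}\sum_{j\ne i}m_jc_{ij}(\bi_i-\bi_j),\]
and $c_{ji}=c_{ij}$, $c'_{ji}=c'_{ij}$. The matrices are linear in $m$. The null vector $(1,\dots,1)$ of $\mathsf M$ is the mode removed in the definition of $\cL$.

For fixed $a$, we express (N1) and (N2) through the nonvanishing of countably many polynomials in $m$. We then check near $m^0=(1,0,\dots,0)$ that these polynomials are not identically zero.

At $m^0$ both matrices are triangular, with eigenvalues $0$ and $\gamma_j=c_{1j}/\sqrt{a_j}$, $j\ge2$. These are distinct, since $\gamma_j>0$ is a strictly decreasing function of $a_j$. So near $m^0$ the eigenvalues and eigenvectors are analytic. Denote the horizontal frequencies by $g_1,\dots,g_n$ and the vertical ones by $g_2',\dots,g_n'$. At $m^0$ we have $g_1=0$ and $g_j=-g'_j=\gamma_j$. Let $m^j(t)$ be the mass vector with $m_1=1$, $m_j=t$ and all other masses zero.

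\subsection{Condition (N1)}
For a given $l$, the product of $l\cdot\om$ over all orderings of the horizontal frequencies and of the vertical frequencies is a polynomial in $m$. Assume that
\begin{equation}\label{eq:indep}
\gamma_2,\dots,\gamma_n\ \text{ are rationally independent.}
\end{equation}
If the polynomial is identically zero, then one of its factors $\sum l_jg_j+\sum l_j'g_j'$ vanishes identically near $m^0$. Evaluating at $m^0$ gives $l_j=l_j'$ for $j\geq2$.

At $m^j(t)$, $t>0$, each massless planet has $g_i+g_i'=0$. The equality of the traces of $\mathsf M$ and $\mathsf M'$ gives $g_1+g_j+g_j'=0$. Also $g_1>0$, because $c'_{1j}<c_{1j}$. The relation becomes $(l_1-l_j)g_1=0$. So all entries of $l$ are equal, and $l\cdot\one=0$ forces $l=0$. The relation with equal entries is Herman's resonance; compare \cite{F}.

\subsection{Condition (N2)}
Suppose that $f_0f_1$ does not vanish on any horizontal eigenvector, and that $\bi_1-\bi_2$ does not vanish on any vertical eigenvector in $\cL$. By Lemma \ref{lm:f}, $f$ then contains $w_j^q$ for every horizontal mode $j$, and $w_1^{q-2}w_j^2$ for every vertical mode $j$. This implies (N2).

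The polynomial $f_0f_1$ is a product of linear forms $L(\be_1,\be_2)$. Such a form vanishes on no eigenvector if $\det(L,L\mathsf M',\dots,L\mathsf M'^{\,n-1})\ne0$, and for simple spectrum the converse holds. The same applies to $\bi_1-\bi_2$ and $\mathsf M$, on the quotient by the null vector. These determinants are polynomials in $m$. So it suffices to show that, on each eigenvector branch near $m^0$, the relevant form is not identically zero.

For the horizontal modes $1$ and $2$, use $m^2(t)$. At $t=0$, the pair $(\be_1,\be_2)$ is proportional to $(c_{12},c_{12}')$ and to $(0,1)$ respectively. For $t\ne0$, neither is an eigenvector of the upper $2\times2$ block of $\mathsf M'$. So both directions vary with $t$, and $L$ cannot vanish identically on them. For the vertical mode $2$, we have $(\bi_1,\bi_2)=(0,1)$ at $m^0$.

For the horizontal mode $j\ge3$, use $m^j(t)$ and normalize $\be_j=1$. The first two rows of the eigenvalue equation give
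\[\be_1=-\frac{tc'_{1j}}{\sqrt{a_1}\,\gamma_j}+O(t^2),\qquad
\lim_{t\to0}\frac{\be_2}{\be_1}=\frac{c_{12}'-\sqrt{a_1}\,\gamma_jc'_{2j}/c'_{1j}}{\sqrt{a_2}\,(\gamma_2-\gamma_j)}.\]
The limit is an analytic function of $a_j>a_2$. It is unbounded as $a_j\to a_2$, because $c'_{2j}\to\infty$. So for all but countably many $a_j$ it avoids the roots of $f_0f_1$. For the vertical mode $j$, the same formula holds with $c$ in place of $c'$, and the limit differs from $1$ for all but countably many $a_j$.

\subsection{Choice of $\cS$ and $\mathcal N$}
Take $a_1$ rational and $a_2=(k_2/k_1)^{2/3}a_1$, with $k_1,k_2$ as in Definition \ref{def:res}. These pairs are dense. For each of them, almost every $(a_3,\dots,a_n)$ satisfies the Diophantine condition, condition \eqref{eq:indep}, and the conditions on $a_j$ just found. Choose a countable dense set of such vectors. This defines $\cS$.

Each $a\in\cS$ gives countably many nonzero polynomials in $m$. Let $\mathcal N$ be the union of all their zero sets. The planar conditions are contained in the spatial ones checked above. \qed

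\begin{thebibliography}{GKMR}
\bibitem[A1]{A1} V. I. Arnold, \emph{Small denominators and problems of stability of motion in classical and celestial mechanics}, Russian Math. Surveys 18 (1963).
\bibitem[A2]{A2} V. I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. 5 (1964).
\bibitem[Bo]{Bo} S. Bolotin, \emph{Local adiabatic invariants near a homoclinic set of a slow--fast Hamiltonian system}, Proc. Steklov Inst. Math. 310 (2020).
\bibitem[BG]{BG} N. Br\"annstr\"om, V. Gelfreich, \emph{Drift of slow variables in slow-fast Hamiltonian systems}, Physica D 237 (2008).
\bibitem[CG]{CG} M. Capi\'nski, M. Gidea, \emph{Arnold diffusion in the full three-body problem}, arXiv:2504.09273.
\bibitem[CP1]{CP1} L. Chierchia, G. Pinzari, \emph{The planetary $N$-body problem: symplectic foliation, reductions and invariant tori}, Invent. Math. 186 (2011).
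\bibitem[CP2]{CP2} L. Chierchia, G. Pinzari, \emph{Planetary Birkhoff normal forms}, J. Mod. Dyn. 5 (2011).
\bibitem[CFG1]{CFG1} A. Clarke, J. F\'ejoz, M. Guardia, \emph{Why are inner planets not inclined?}, arXiv:2210.11311.
\bibitem[CFG2]{CFG2} A. Clarke, J. F\'ejoz, M. Guardia, \emph{A counterexample to the theorem of Laplace--Lagrange on the stability of semimajor axes}, arXiv:2303.05979.
\bibitem[DKRS]{DKRS} A. Delshams, V. Kaloshin, A. de la Rosa, T. M. Seara, \emph{Global instability in the restricted planar elliptic three body problem}, Comm. Math. Phys. 366 (2019).
\bibitem[F]{F} J. F\'ejoz, \emph{D\'emonstration du `th\'eor\`eme d'Arnold' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman)}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem[FGKR]{FGKR} J. F\'ejoz, M. Guardia, V. Kaloshin, P. Rold\'an, \emph{Kirkwood gaps and diffusion along mean motion resonances in the restricted planar three-body problem}, J. Eur. Math. Soc. 18 (2016).
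\bibitem[FMT]{FMT} P. Felmer, S. Mart\'inez, K. Tanaka, \emph{High-frequency chaotic solutions for a slowly varying dynamical system}, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem[GT]{GT} V. Gelfreich, D. Turaev, \emph{Unbounded energy growth in Hamiltonian systems with a slowly varying parameter}, Comm. Math. Phys. 283 (2008).
\bibitem[GKMR]{GKMR} M. Guardia, V. Kaloshin, P. Mart\'in, P. Rold\'an, \emph{Stochastic behavior along mean motion resonances in the restricted planar 3-body problem}, arXiv:2603.19894.
\bibitem[HM]{HM} S. P. Hastings, J. B. McLeod, \emph{Chaotic motion of a pendulum with oscillatory forcing}, Amer. Math. Monthly 100 (1993).
\bibitem[H]{H} M. Herman, \emph{Some open problems in dynamical systems}, Doc. Math., Extra Vol. ICM II (1998), 797--808.
\bibitem[MD]{MD} C. D. Murray, S. F. Dermott, \emph{Solar System Dynamics}, Cambridge University Press, 1999.
\bibitem[Nei]{Nei} A. I. Neishtadt, \emph{Jumps of the adiabatic invariant on crossing the separatrix, and the origin of the Kirkwood gap 3:1}, Dokl. Akad. Nauk SSSR 295 (1987), 47--50.
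\bibitem[Ne]{Ne} N. N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977), 1--65.
\bibitem[Ni]{Ni} L. Niederman, \emph{Stability over exponentially long times in the planetary problem}, Nonlinearity 9 (1996), 1703--1751.
\bibitem[P]{P} G. Pinzari, \emph{Aspects of the planetary Birkhoff normal form}, Regul. Chaotic Dyn. 18 (2013).
\bibitem[W]{W} J. Wisdom, \emph{A perturbative treatment of motion near the 3/1 commensurability}, Icarus 63 (1985).
\bibitem[X1]{X1} J. Xue, \emph{Continuous averaging proof of the Nekhoroshev theorem}, arXiv:1210.3884.
\bibitem[X2]{X2} J. Xue, \emph{Arnold diffusion in a restricted planar four-body problem}, arXiv:1210.3882.
\end{thebibliography}

\end{document}
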